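\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{exm}[subsection]{Example}

\newcommand{\A}{{\mathcal A}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\la}{{\lambda}}
\newcommand{\om}{{\omega}}
\newcommand{\Om}{{\Omega}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Arrangements and twisted logarithmic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
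We use convexity and Hodge theory to bound the rank of a hyperplane
arrangement in terms of the twisted differential forms which it carries.
If a rational rank one local system on the complement admits a non-zero
logarithmic $q$-form, then the hyperplanes with non-trivial monodromy
have rank at most $4q$. This holds for all complex arrangements, and is
best possible for every $q$. It determines exactly which Hodge types of
local system cohomology can occur in arbitrarily large rank. In rank
greater than $4q$, the monodromy of the Milnor fiber acts trivially on
logarithmic $q$-forms. The proof rests on a Sylvester-Gallai theorem in
higher codimension, which was conjectured by Geelen and Kroeker and is
established here.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\A=\{H_1,\dots,H_n\}$ be a central arrangement in $\C^\ell$, where
$H_j=\ker\alpha_j$, and denote its complement by $M$. A vector of weights
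$\la\in\C^n$ determines the multivalued function
$\Phi=\prod\alpha_j^{\la_j}$ and a rank one local system $\LL$ on $M$. Put
\[
r(\la)=\operatorname{codim}\bigcap_{\la_j\notin\Z}H_j .
\]
This is the rank of the {\em support} of $\LL$, the set of hyperplanes
about which the monodromy is non-trivial. Affine arrangements are treated
by coning.

Cohen and Orlik \cite{CO} studied $H^*(M;\LL)$ for resonant weights, where
cohomology appears in unexpectedly low degree. They singled out the
{\em rational} local systems, those with $\la\in\Q^n$, which compute the
cohomology of the Milnor fiber and of all finite abelian covers of $M$.
Their upper and lower bounds require a calculation in the Orlik-Solomon
algebra of the given arrangement. We ask instead what restrictions hold
for all arrangements at once: how large can the support be, if there is
cohomology in a given degree?

For rational $\la$, the group $H^q(M;\LL)$ is an eigenspace in the
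cohomology of a finite cover, and so has Hodge and weight filtrations. The
Hodge types $(a,b)$ which may occur satisfy $a\le q$, $b\le q$ and
$a+b\ge q$. The subspace $F^qH^q(M;\LL)$ consists of the logarithmic forms
$\Phi\,\eta$, with $\eta$ a regular $q$-form on $M$. Our main result is:

\begin{thm}
\label{thm:main}
Let $\LL$ be a rational local system on the complement of any complex
arrangement. If $F^qH^q(M;\LL)\neq0$, then
\[
r(\la)\le 4q.
\]
For every $q$, there is an example with $r(\la)=4q$.
\end{thm}

No condition is placed on the number of hyperplanes, the multiplicities of
the edges, or the order of the monodromy. Together with a family of
examples, the theorem decides for each Hodge type whether it bounds the
rank.

\begin{thm}
\label{thm:types}
If $\la$ is rational and $r(\la)>4q$, then every Hodge type $(a,b)$ of
$H^q(M;\LL)$ satisfies
\[
1\le a\le q-1,\qquad 1\le b\le q-1,\qquad a+b\ge q.
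\]
Conversely, each such type occurs with $r(\la)$ arbitrarily large.
\end{thm}

The usual vanishing theorems, such as that of Cohen-Dimca-Orlik
\cite{CDO}, assume that the monodromy about certain dense edges is
non-trivial, and say nothing when this fails. The earlier results closest
to Theorem~\ref{thm:main} concern $q=1$. Pereira and Yuzvinsky \cite{PY}
showed that a pencil with three completely reducible members involves at
most five variables. This bounds the rank along components of the first
resonance variety. The monodromy on the first cohomology of the Milnor
fiber was computed for graphic arrangements by M\u{a}cinic and Papadima
\cite{MP}, and for reflection arrangements in work completed by Dimca
\cite{Di}. Recently Xie, Yu and Zheng \cite{XYZ} used holomorphic
$1$-forms to prove that, in rank at least three, its eigenvalues have
order at most five. Theorem~\ref{thm:types} shows that this monodromy is
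trivial for every arrangement of rank at least five, and restricts the
monodromy in all higher degrees; see Section~\ref{sec:apps}.

The proof of Theorem~\ref{thm:main} has a Hodge theoretic part and a
geometric part. In the first, we specialize a form along edges. Either it
breaks into forms of lower degree, or it survives in a localization of
rank at most $q+1$. In the latter case it survives in every larger
localization as well. This is impossible if a larger localization fibers
over the given one with a product of too many factors as fiber. The
geometric part supplies such localizations.

\begin{thm}
\label{thm:SGintro}
A complex central arrangement of rank at least $3q+1$ has an edge of
codimension $q+1$ which lies on exactly $q+1$ hyperplanes.
\end{thm}

For $q=1$ this is Kelly's theorem \cite{Ke}. The general statement is
\cite[Conjecture~1.4]{GK}, and Geelen and Kroeker prove it there with
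$4^q$ in place of $3q+1$. See \cite{DSW,KL} for related results. We need a
slight refinement, Theorem~\ref{thm:SG}.

Several of the ideas used below are borrowed. The choice of an extremal
hyperplane comes from Hansen's proof of the real Sylvester-Gallai theorem
in higher dimensions \cite{Ha}, and the resulting inequality over $\C$ is
of the kind used by Elkies, Pretorius and Swanepoel \cite{EPS}. The trace
estimate in Proposition~\ref{prop:majority} is a variant of the scaling
method of \cite{DSW}; compare \cite{BP}. The use of closedness in
Lemma~\ref{lem:local} follows Bogomolov \cite{Bo}.

\section{Boolean Flats}
\label{sec:flats}

This section contains the incidence geometry, and makes no reference to
local systems.

\subsection{Preliminaries}
A {\em configuration} is a finite set $E$ of pairwise non-proportional,
non-zero vectors which span a complex vector space $U$. We rescale these
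vectors freely. A {\em flat} is a subspace spanned by a subset of $E$, and
a {\em wall} is a flat of codimension one. Each flat $W$ carries the
configuration $E\cap W$. If $E$ is the set of linear forms defining an
arrangement, flats of dimension $k$ correspond to edges of codimension $k$.

A flat of dimension $k$ is {\em Boolean} if it contains exactly $k$
elements of $E$. It is {\em almost Boolean} if it is the direct sum of one
flat of dimension two and $k-2$ flats of dimension one, and each element
of $E$ in it lies in one of these summands. A Boolean flat of dimension at
least two is almost Boolean. We prove the following, which contains
Theorem~\ref{thm:SGintro}.

\begin{thm}
\label{thm:SG}
Let $E$ be a configuration in $U$, and let $q\ge1$.
\begin{enumerate}
\item If $\dim U\ge 3q+1$, there is a Boolean flat of dimension $q+1$.
\item If $\dim U\ge 3q$, there is an almost Boolean flat of dimension
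$q+1$.
\end{enumerate}
\end{thm}

Fix a {\em generic} vector $x\in U$, one which lies in no wall. A
{\em coefficient} of a non-zero vector $z\in U$ is a number $c$ such that
$x-cz$ lies in a wall. The coefficients of $z$ form a finite non-empty
subset of $\C^*$. We call $z$ {\em supporting} if they lie in an open
half-plane bounded by a line through $0$. This property is unchanged by
rescaling $z$. We call $(E,x)$ {\em convex} if every element of $E$ is
supporting.

\begin{lem}
\label{lem:project}
Let $U=W\oplus W'$, where $W\ne0$ and $W'$ are flats, and let $\pi:U\to W$
be the projection. Then $\pi x$ is generic for $E\cap W$. If $z$ is
supporting for $(E,x)$, then $\pi z$ is zero or supporting for
$(E\cap W,\pi x)$. In particular, if $(E,x)$ is convex, so is
$(E\cap W,\pi x)$.
\end{lem}
\begin{proof}
If $\pi x-c\,\pi z$ lies in a wall $G$ of $W$, then $x-cz$ lies in the
wall $G\oplus W'$ of $U$.
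\end{proof}

\subsection{Extremal walls}
\label{subsec:extremal}
Suppose $\dim U\ge2$, and let $e\in E$. Rescale $e$ so that $1$ is a
coefficient of $e$ of largest modulus. Then $x=e+x'$, where $x'$ lies in a
wall $\Pi$ not containing $e$. We call $\Pi$ an {\em extremal wall} for
$e$. After rescaling, the elements of $E\setminus\Pi$ other than $e$ have
the form $e+z$ with $0\ne z\in\Pi$. Denote the set of these vectors $z$ by
$Z_e$.

\begin{lem}
\label{lem:extremal}
Every $z\in Z_e$ is supporting for $(E\cap\Pi,x')$.
\end{lem}
\begin{proof}
Suppose that $x'-cz$ lies in a wall $G$ of $\Pi$. Then
\[
x-(1-c)e=(x'-cz)+c(e+z)
\]
lies in the wall $G+\C(e+z)$ of $U$. Hence $|1-c|\le1$. Since $c\neq0$, it
follows that $\operatorname{Re}c>0$.
\end{proof}

For convex configurations, more can be said about $Z_e$.

\begin{lem}
\label{lem:triangle}
Assume that $(E,x)$ is convex. Let $W$ be a flat of codimension two in
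$\Pi$, and let $b_1,b_2,b_3\in E\cap\Pi$ be pairwise independent modulo
$W$. Then for some $j$, no element of $Z_e$ is congruent modulo $W$ to a
non-zero multiple of $b_j$.
\end{lem}
\begin{proof}
We compute modulo $W$. Rescale so that $b_1+b_2+b_3=0$, and write
$x=e+t_1b_1+t_2b_2+t_3b_3$. The $t_j$ are distinct because $x$ is generic.
Number them so that $|t_1-t_2|$ is the largest of the three distances. We
show that $j=3$ has the required property. If not, $E$ contains an element
$f=e+(t_3-s)b_3$ with $s\neq t_3$, and
$x=f+t_1b_1+t_2b_2+sb_3$. The walls spanned by $W$ and two of the vectors
$e,f,b_1,b_2,b_3$ give the following coefficients:
\[
\begin{array}{ll}
b_1:& t_1-t_2,\quad t_1-t_3,\quad t_1-s;\\
b_2:& t_2-t_1,\quad t_2-t_3,\quad t_2-s;\\
b_3:& t_3-t_1,\quad t_3-t_2,\quad s-t_1,\quad s-t_2;\\
e:& 1,\quad (t_1-s)/(t_3-s),\quad (t_2-s)/(t_3-s).
\end{array}
\]
Each row lies in an open half-plane. By the choice of $\Pi$,
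\begin{equation}
\label{eq:far}
|s-t_1|\le|s-t_3|\quad\text{and}\quad |s-t_2|\le|s-t_3|.
\end{equation}

Suppose that the segment $[t_3,s]$ meets the real line through $t_1$ and
$t_2$, at a point $w$. By the first row, $t_1-w$ is a positive multiple of
$t_1-t_2$. By the second, $t_2-w$ is a positive multiple of $t_2-t_1$. So
$w-t_1$ and $w-t_2$ point in opposite directions. But both lie in the
half-plane of the third row, which is absurd. Hence $t_1,t_2,t_3$ are the
vertices of a triangle, and the barycentric coordinates $(u_1,u_2,u_3)$ of
$s$ satisfy $u_3>0$.

The real affine function $h(w)=|w-t_1|^2-|w-t_3|^2$ satisfies $h(t_1)<0$,
$h(t_2)\ge0$, $h(t_3)>0$ and $h(s)\le0$. Thus $u_2\ge0$ implies $u_1>0$.
By symmetry, $u_1\ge0$ implies $u_2>0$. By \eqref{eq:far}, the Euclidean
inner product of $s-t_3$ with $t_i-t_3$ is positive for $i=1,2$. Since
$s-t_3=u_1(t_1-t_3)+u_2(t_2-t_3)$, the numbers $u_1$ and $u_2$ are not
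both negative. So all the $u_i$ are positive, and the relation
$\sum u_i(t_i-s)=0$ contradicts the last row.
\end{proof}

Write $\Pi=C_1\oplus\dots\oplus C_k$, where the $C_j$ are the spans of the
connected components of the matroid of $E\cap\Pi$. Let $\pi_j:\Pi\to C_j$
be the projections.

\begin{lem}
\label{lem:avoid}
If $(E,x)$ is convex, each $C_j$ has a wall $W_j$ which contains no
non-zero vector of $\pi_j(Z_e)$.
\end{lem}
\begin{proof}
Let $W\ne\Pi$ be a flat in $\Pi$, and let $B\subset(E\cap\Pi)\setminus W$
span $\Pi/W$ and represent a connected matroid there. We claim that $\Pi$
has a wall $W'\supset W$ with $W'\cap Z_e\subset W$. The lemma is the case
$W=\bigoplus_{i\neq j}C_i$, $B=E\cap C_j$.

We use induction on $|B|$. If $\dim\Pi/W=1$, take $W'=W$. Otherwise the
matroid has a circuit with at least three elements. So three elements of
$B$ are pairwise independent modulo a suitable flat of codimension two in
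$\Pi$ which contains $W$. By Lemma~\ref{lem:triangle}, one of them, $b$,
satisfies $(W+\C b)\cap Z_e\subset W$. By Tutte's theorem
\cite[Theorem~4.3.1]{Ox}, either the deletion or the contraction of an
element of a connected matroid is connected. Apply the induction
hypothesis to $(W,B\setminus b)$ in the first case, and to
$(W+\C b,B\setminus b)$ in the second.
\end{proof}

\begin{prop}
\label{prop:convex}
A convex configuration of dimension $d$ has a Boolean flat of dimension
$\lceil d/2\rceil$. If $d\ge2$ is even, it also has an almost Boolean flat
of dimension $d/2+1$.
\end{prop}
\begin{proof}
We use induction on $d$, the cases $d\le1$ being clear. By
Lemma~\ref{lem:project}, the induction hypothesis applies to all proper
flats. Take any $e\in E$, and let $\Pi$, $C_j$, $W_j$ be as above. Put
$d_j=\dim C_j$, and let $m$ be the number of odd $d_j$. Then
$\sum d_j=d-1$, so $m\equiv d-1\pmod 2$. Adding Boolean flats of the
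$C_j$, we obtain a Boolean flat of dimension $(d-1+m)/2$. If $m\ge2$, this
proves both assertions. If $m=1$, it proves the first.

By Lemma~\ref{lem:avoid}, the only element of $E\setminus\Pi$ in
$\C e\oplus\bigoplus W_j$ is $e$. Let $I_j\subset W_j$ be a Boolean flat
of dimension $\lfloor d_j/2\rfloor$. If $m=0$, then $d$ is odd, and
$\C e\oplus\bigoplus I_j$ is Boolean of dimension $(d+1)/2$.

It remains to prove the second assertion when $m=1$, with $d_1$ odd. If
$d_1\ge3$, let $J\subset W_1$ be an almost Boolean flat of dimension
$(d_1+1)/2$. If $d_1=1$, let $J=C_1$. The flat
$\C e\oplus J\oplus\bigoplus_{j>1}I_j$ has dimension $d/2+1$. In the first
case it is clearly almost Boolean. In the second case, an element $e+z$ of
$E$ in it has $\pi_jz=0$ for $j>1$, and so lies in the plane
$\C e\oplus C_1$. Again the flat is almost Boolean.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SG}]
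Put $U_0=U$ and $x_0=x$. If $(E\cap U_{j-1},x_{j-1})$ is not convex,
choose an element $e_j$ of it which is not supporting. Let $U_j$ be an
extremal wall of $U_{j-1}$ for $e_j$, and let $x_j$ be the projection of
$x_{j-1}$ to $U_j$ along $e_j$. After $t$ steps we reach a convex
configuration $(E\cap U_t,x_t)$.

The flat spanned by $e_1,\dots,e_t$ is Boolean. Indeed, suppose that $E$
contains $c_ie_i+\dots+c_ke_k$, where $i<k$ and $c_ic_k\neq0$. By
Lemma~\ref{lem:extremal}, the vector $c_{i+1}e_{i+1}+\dots+c_ke_k$ is
supporting in $U_i$. By Lemma~\ref{lem:project}, its projection $c_ke_k$
is supporting in $U_{k-1}$, contrary to the choice of $e_k$.

If $t\ge q+1$, we are finished. Otherwise $\dim U_t\ge\dim U-q$. Apply
Proposition~\ref{prop:convex} to a flat in $U_t$ of dimension $2q+1$ for
(1), and of dimension $2q$ for (2).
\end{proof}

\subsection{A two-colored version of Kelly's theorem}
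Forms of degree one call for a different incidence result.

\begin{prop}
\label{prop:majority}
Let $E$ be a configuration in $U$, and let $T\subset E$ be non-empty.
Suppose that each flat of dimension two which meets $T$ contains at least
three elements of $E$, more than half of them in $T$. Then $\dim U\le3$.
\end{prop}
\begin{proof}
Suppose not. Passing to a flat which meets $T$, we may assume that
$\dim U=4$. Let $W\subset W'$ be flats of consecutive dimensions, with
$t_0\in T\cap W$. The planes through $t_0$ show that at least half of the
elements of $E$ in $W'\setminus W$ belong to $T$. Joining one such element
to the elements of $T\cap W$, we see that $W'\setminus W$ contains more
than $|T\cap W|$ elements of $E$. Therefore $|T\cap W'|>\frac32|T\cap W|$.
In particular $|T|\ge7$, and every subspace of dimension $k=1,2,3$ contains
fewer than $k|T|/4$ elements of $T$.

This is the condition for $T$ to be a stable set of points in $\PP(U)$
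\cite[Chapter~3]{MFK}. By the Kempf-Ness theorem \cite{KN}, there is a
Hermitian inner product on $U$ for which
$\sum_{t\in T}P_t=\frac{|T|}{4}\id$, where $P_v$ denotes orthogonal
projection onto $\C v$. Put $g(v,w)=\tr(P_vP_w)-\frac14$. Then
$\sum_{t\in T}g(t,w)=0$ for every $w\ne0$. Summing over ordered pairs, we
get
\begin{equation}
\label{eq:trace}
\sum_{t\neq t'\in T}g(t,t')+2\sum_{t\in T,\ v\in E\setminus T}g(t,v)
=-\tfrac34|T|<0.
\end{equation}
Group the terms according to the plane spanned by the pair. Suppose that
such a plane contains $\tau$ elements of $T$ and $\sigma$ other elements,
and let $A$ and $B$ be the corresponding sums of projections. Since $A+B$
has rank two, $\tr(A+B)^2\ge(\tau+\sigma)^2/2$. Also
$\tr B^2\le\sigma^2$. So the plane contributes
\[
\tr(A+B)^2-\tr B^2-\tau-\frac{\tau(\tau-1)+2\tau\sigma}{4}
\ \ge\ \frac{\tau(\tau-3)+2\sigma(\tau-\sigma)}{4}.
\]
By hypothesis, either $(\tau,\sigma)=(2,1)$, or $\tau\ge3$ and
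$\sigma<\tau$. In both cases the right side is non-negative, contradicting
\eqref{eq:trace}.
\end{proof}

\section{Specialization of Logarithmic Forms}
\label{sec:forms}

We now attach to a twisted logarithmic form its leading terms along linear
subspaces, and show that enough of these are non-zero.

\subsection{Preliminaries}
A regular form on a smooth complex variety is {\em logarithmic} if it has
logarithmic poles along the boundary of a smooth compactification with
normal crossings. We use the following facts from \cite[\S3.2]{De}. The
notion is independent of the compactification. Logarithmic $q$-forms are
closed, and map isomorphically onto $F^qH^q$. They are preserved by
pull-back, exterior product and residue, and they satisfy the K\"unneth
formula. A regular form is logarithmic if its restriction to a dense open
set is.

It is convenient to let the arrangement vary. Let $U$ be the space of
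linear forms on $V=U^*$. A {\em weight} on $U$ is a function
$\la:\PP(U)\to\Q/\Z$ with finite support. We identify points of $\PP(U)$
with linear forms, write $S(\la)\subset U$ for the span of $\supp\la$, and
put $r(\la)=\dim S(\la)$. Lift the values of $\la$ to $\frac1N\Z$, and let
$\Phi=\prod\alpha^{\la(\alpha)}$. Let $M$ be the complement of a central
arrangement $\A\supset\supp\la$, and let $M_N\to M$ be the cover obtained
by extracting $N$-th roots of all $\alpha\in\A$. For a regular $q$-form
$\eta$ on $M$, we call $\om=\Phi\,\eta$ logarithmic if it is so on $M_N$.
Denote by
\[
\Om^q(U,\la)
\]
the union over all $\A$ of the spaces of these forms. For fixed $\A$ they
make up $F^qH^q(M;\LL)$. (The opposite convention for $\LL$ replaces $\la$
by $-\la$, and does not affect $r(\la)$.)

Let $s=0$ be a boundary divisor of a normal crossing compactification of
$M$. The {\em order} of $\om$ along it is the largest $\mu\in\frac1N\Z$
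for which $s^{-\mu}\om$ is a holomorphic section of the bundle of
logarithmic forms near a general point. Then $\om$ is logarithmic if and
only if all these orders are non-negative, see \cite[\S3]{EV}.

Logarithmic functions are locally constant, so $\Om^0(U,\la)=0$ unless
$\la=0$, and $\Om^0(U,0)=\C$. Elements of $\Om^q(U,\la)$ are invariant
under the scaling of $V$, since a connected group acts trivially on
cohomology.

\subsection{Specialization}
Let $X\subset U$ be any subspace. Let $\la_X$ be the restriction of $\la$
to $\PP(X)$, and define a weight $\la^X$ on $U/X$ by
\[
\la^X(Y/X)=\sum_{\alpha\in\PP(Y)\setminus\PP(X)}\la(\alpha),
\qquad \dim Y/X=1.
\]
These are the induced weights on the localization and on the restriction
of $\A$ at the subspace $\{X=0\}$ of $V$. Denote the complements of these
two arrangements by $M_X\subset X^*$ and $M^X\subset(U/X)^*$. Choose
coordinates $(x,y)$ on $V$, where $x$ is a basis of $X$, and put
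$\phi_s(x,y)=(sx,y)$.

\begin{prop}
\label{prop:sp}
For $\om\in\Om^q(U,\la)$, the limit $\spe_X\om=\lim_{s\to0}\phi_s^*\om$
exists, and
\[
\spe_X\om=\sum_{i+j=q}\spe_X^{i,j}\om,\qquad
\spe_X^{i,j}\om\in\Om^i(X,\la_X)\otimes\Om^j(U/X,\la^X).
\]
It does not depend on the choice of $y$. If $X\subset Z$, then
\begin{equation}
\label{eq:coass}
(\spe_X\otimes\id)\circ\spe_Z=(\id\otimes\spe_{Z/X})\circ\spe_X .
\end{equation}
\end{prop}
\begin{proof}
Let $\mathcal M\subset\C\times V$ be the set of $(s,x,y)$ with
$\alpha(x)\ne0$ for $\alpha\in\A\cap X$ and $\alpha(sx,y)\neq0$ for
$\alpha\in\A\setminus X$. Its fiber over $s=0$ is $M_X\times M^X$, and
$\phi$ maps the remaining fibers to $M$. Extract $N$-th roots of $s$ and
of the functions just listed. On the resulting smooth variety, $\phi^*\om$
is logarithmic off the divisor $s^{1/N}=0$. So its restrictions to the
fibers depend holomorphically on $s^{1/N}$ near $0$. The limit is the
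residue of $d\log s^{1/N}\wedge\phi^*\om$, which is logarithmic. The
K\"unneth formula gives the decomposition.

A different choice of $y$ composes $\phi_s$ with a map
$(x,y)\mapsto(x,y+sAx)$, which does not change the limit. For
\eqref{eq:coass}, apply the same construction to
$(x,y,z)\mapsto(stx,ty,z)$, where $(x,y)$ is a basis of $Z$. The
restrictions to the fibers are holomorphic in $(s^{1/N},t^{1/N})$ near the
origin, so the two iterated limits agree.
\end{proof}

Write $\om_X=\spe_X^{q,0}\om\in\Om^q(X,\la_X)$. Then $\om_U=\om$, and
$(\om_Z)_X=\om_X$ for $X\subset Z$. If $\la(\alpha)=0$, then
$\spe_{\C\alpha}^{1,q-1}\om$ is the tensor product of $d\log\alpha$ with
the residue of $\om$ along $\alpha=0$. It is non-zero exactly when $\om$
has a pole there.

A non-zero component may be written
$\spe_X^{i,j}\om=\sum\theta_k\otimes\theta_k'$, with both families
linearly independent. We call the $\theta_k$ its {\em left factors} and
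the $\theta'_k$ its {\em right factors}. Formula \eqref{eq:coass} yields
two rules, for $W\subset X\subset Z$:
\begin{align}
\spe_W^{a,b}\theta_k\neq0\ \text{ for some $k$}
&\quad\Longrightarrow\quad \spe_W^{a,\,b+j}\om\neq0,
\label{eq:down}\\
\spe_{Z/X}^{a,b}\theta'_k\neq0\ \text{ for some $k$}
&\quad\Longrightarrow\quad \spe_Z^{i+a,\,b}\om\neq0.
\label{eq:up}
\end{align}

\begin{lem}
\label{lem:residue}
Let $0\ne\om\in\Om^q(U,\la)$, and put $S=S(\la)$.
\begin{enumerate}
\item If $\om$ has no pole along any $\alpha\notin S$, then $\om$ is pulled
back from $\Om^q(S,\la)$.
\item There are an integer $m\ge0$ and a subspace $X\supset S$ such that
\[
\dim X=r(\la)+m,\qquad \om_X\ne0,\qquad \Om^{q-m}(S,\la)\neq0.
\]
If $\la=0$, then $\dim X=q$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), $\om$ is logarithmic on the product of an arrangement complement
in $S^*$ with an affine space. The only logarithmic forms on an affine
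space are the constants.

For (2), let $m$ be the largest dimension of a subspace $A$ with
$A\cap S=0$ and $\spe_A^{\dim A,\,q-\dim A}\om\neq0$; the subspace $A=0$
qualifies. Fix such an $A$ of dimension $m$. The isomorphism
$S\simeq(S+A)/A$ carries $\la$ to $\la^A$. By maximality and
\eqref{eq:up}, the right factors have no poles outside $(S+A)/A$. By (1),
they are pulled back from $\Om^{q-m}(S,\la)$. So they are unchanged by
specialization at $(S+A)/A$, and \eqref{eq:up} gives $\om_{S+A}\neq0$. If
$\la=0$, then $S=0$, which forces $m=q$.
\end{proof}

\begin{lem}
\label{lem:local}
Let $0\neq\om\in\Om^q(U,\la)$, where $\dim U\ge q+2$, and let
$\alpha\in\supp\la$. Then $\spe_X\om\neq0$ for some proper subspace $X$
containing $\alpha$.
\end{lem}
\begin{proof}
Choose $\A$ spanning $U$, with $\om$ defined on its complement
$M\simeq\PP(M)\times\C^*$. Compactify $\PP(M)$ by blowing up all edges in
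order of increasing dimension \cite{DP}, and compactify $\C^*$ by $\PP^1$.
The first factor has a boundary divisor $D_X$ for each proper non-zero
flat $X$. For $\beta\in\A$,
\[
\operatorname{div}(\beta/\alpha)
=\sum_{X\ni\beta}D_X-\sum_{X\ni\alpha}D_X .
\]
The functions $x_i/x_1$, $y_j/y_1$ and $x_1/y_1$ are coordinates at a
general point of $D_X$, and the last one defines $D_X$. The map $\phi_s$
multiplies this coordinate by $s$, and fixes $y_1$ and the other
coordinates. As $\om$ is invariant under scaling, it has positive order
along $D_X$ if and only if $\spe_X\om=0$.

If the lemma fails, then $(\beta/\alpha)^{1/N}\om$ is therefore
logarithmic for every $\beta\in\A$. This form and $\om$ are both closed,
so $d\log(\beta/\alpha)\wedge\om=0$. The forms $d\log(\beta/\alpha)$ span
a space of dimension $\dim U-1>q$ at each point. Hence $\om=0$, a
contradiction.
\end{proof}

\section{The Rank Bound}
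\label{sec:bound}

In this section we prove the inequality of Theorem~\ref{thm:main}, in the
following form.

\begin{thm}
\label{thm:bound}
If $\Om^q(U,\la)\neq0$, then $r(\la)\le4q$.
\end{thm}

We first treat two cases directly, and then reduce to them by induction.

\subsection{Degree one}
Here the leading coefficient along a single hyperplane produces a
configuration to which Proposition~\ref{prop:majority} applies.

\begin{prop}
\label{prop:one}
If $S(\la)=U$ and $\Om^1(U,\la)\neq0$, then $\dim U\le4$.
\end{prop}
\begin{proof}
We may assume that $\dim U\ge3$. Let $0\neq\om\in\Om^1(U,\la)$. For
$\beta\in\supp\la$, the order $\nu_\beta$ of $\om$ along $\beta=0$ is
positive and is not an integer. Choose $\alpha\in\supp\la$ for which
$\nu=\nu_\alpha$ is least. Since $\om$ is closed, its leading term along
$H=\ker\alpha$ is $d(\alpha^\nu g)$. Here $g$ is a non-zero multivalued
function on $H$, homogeneous of degree $-\nu$. It is the product of a
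polynomial and rational powers of linear forms.

For a subspace $Y\ni\alpha$, let $\ord_Yg$ be the order of vanishing of
$g$ along $\{Y=0\}$. We claim that
\begin{equation}
\label{eq:dichotomy}
\ord_Yg=-\nu\qquad\text{or}\qquad
\ord_Yg\ \ge\sum_{\beta\in Y\cap\,\supp\la,\ \beta\neq\alpha}\nu_\beta .
\end{equation}
Take linear coordinates containing a basis $x_1=\alpha,x_2,\dots$ of $Y$,
and let $\delta=\sum x_i\,\partial/\partial x_i$. This vector field is
tangent to every hyperplane containing $\{Y=0\}$. So near a general point
of that subspace, $\om(\delta)$ is the product of
$\prod_{\beta\in Y\cap\supp\la}\beta^{\nu_\beta}$ and a holomorphic
function. The coefficient of $\alpha^\nu$ in $\om(\delta)$ is
$\nu g+\delta g$. This has the same order along $\{Y=0\}$ as $g$, unless
$\ord_Yg=-\nu$. The claim follows.

Let $E$ be the configuration in $U/\C\alpha$ formed by the images of the
other elements of $\supp\la$. We regard its elements as linear forms on
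$H$. A linear form not proportional to an element of $E$ has integral
exponent in $g$. So \eqref{eq:dichotomy}, for $\dim Y=2$, gives
\[
g=P\prod_{v\in E}v^{\,m_v},
\]
where $P$ is a polynomial prime to all $v\in E$, and for each $v$ either
$m_v=-\nu$ or $m_v\ge\nu$. Put $T=\{v\in E\mid m_v=-\nu\}$. This set is
non-empty, since $g$ has negative degree.

Let $Y/\C\alpha$ be a flat of $E$ of dimension two which contains some
$t\in T$. The restriction of $t^\nu g$ to $t=0$ is non-zero and
homogeneous of degree zero. Its order along $\{Y=0\}$ is at least
$\nu+\ord_Yg$, which is non-negative by \eqref{eq:dichotomy}. The same
holds along every hyperplane of $\{t=0\}$, and there are no other poles.
An effective divisor of degree zero on a projective space is zero. Hence
$\ord_Yg=-\nu$.

Suppose that the flat contains $\tau$ elements of $T$ and $\sigma$ other
elements of $E$. We have shown that
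\[
(\tau-1)\nu=\ord_YP+\sum m_v,
\]
where the sum is over these $\sigma$ elements. Thus $\sigma\le\tau-1$.
Moreover $(\tau,\sigma)\neq(2,0)$, because $\nu\notin\Z$. Since
$\tau+\sigma\ge2$, the hypothesis of Proposition~\ref{prop:majority}
holds, and $\dim U-1\le3$.
\end{proof}

\subsection{Primitive forms}
A {\em splitting} of $\om\in\Om^q(U,\la)$ is a pair $(X,i)$ with
\[
i>0,\qquad \spe_X^{i,q-i}\om\neq0,\qquad \la^X\neq0.
\]
The last two conditions force $i<q$. We call $\om$ {\em primitive} if it
has no splitting. If $\om$ is primitive, then so is every $\om_Z$. This
follows from \eqref{eq:down}, since $(\la_Z)^X$ is the restriction of
$\la^X$ to $Z/X$.

\begin{lem}
\label{lem:small}
If $\om\in\Om^q(U,\la)$ is non-zero and primitive, and $\la\ne0$, then
$\om_X\neq0$ for some $X$ with $\dim X\le q+1$.
\end{lem}
\begin{proof}
Let $W$ be minimal among the subspaces with $\la_W\neq0$ and
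$\spe_W\om\neq0$, and choose $i$ with $\spe_W^{i,q-i}\om\ne0$. Then $i>0$.
By Lemma~\ref{lem:local} for a left factor, and \eqref{eq:down},
minimality implies that $\dim W\le i+1$. Since $\om$ is primitive,
$\la^W=0$. Apply Lemma~\ref{lem:residue}(2) to a right factor. By
\eqref{eq:up}, we obtain $X\supset W$ with $\dim X/W=q-i$ and
$\om_X\neq0$.
\end{proof}

\begin{prop}
\label{prop:primitive}
Let $q\ge2$ and $S(\la)=U$. If $\Om^q(U,\la)$ contains a non-zero
primitive form, then $\dim U\le4q$.
\end{prop}
\begin{proof}
Let $\om$ be such a form, and suppose that $\dim U\ge4q+1$. Take $X$ as in
Lemma~\ref{lem:small}, so that $\dim U/X\ge3q$. The non-zero images of the
elements of $\supp\la$ give a configuration in $U/X$. By
Theorem~\ref{thm:SG}(2), it has an almost Boolean flat $Z/X$ of dimension
$q+1$. The form $\om_Z$ is primitive, and it is non-zero because
$(\om_Z)_X=\om_X$.

We now replace $(U,\la,\om)$ by $(Z,\la_Z,\om_Z)$, and derive a
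contradiction from the following situation. There are subspaces
$Y_1,\dots,Y_q$ containing $X$ with
\[
U/X=Y_1/X\oplus\dots\oplus Y_q/X,\qquad
\dim Y_1/X=2,\qquad \dim Y_j/X=1\ \ (j\ge2).
\]
The support of $\la$ lies in $\bigcup Y_j$, and each $Y_j$ is spanned by
$X$ and elements of the support.

First we check that the remaining poles of $\om$ also lie in
$\bigcup Y_j$. Suppose that $\om$ has a pole along
$\beta\notin\bigcup Y_j$. By primitivity, $\la^{\C\beta}=0$. So for each
$\alpha\in\supp\la$, the support contains an element $\alpha+c\beta$ with
$c\neq0$. Take $\alpha\in Y_2\setminus X$. Then $\alpha+c\beta$ lies in
some $Y_j$ with $j\neq2$, so $\beta$ has a non-zero component in $Y_2/X$.
Since $q+1\ge3$, there is an $\alpha'\in\supp\la$ outside $Y_2+\C\beta$.
The corresponding element $\alpha'+c'\beta$ of the support has a non-zero
component in $Y_2/X$, but does not lie in $Y_2$. This is impossible.

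Thus $\om$ is logarithmic on the complement $M$ of an arrangement
$\A\subset\bigcup Y_j$. The fiber of $M\to X^*$ over a general point $x$
is a product
\[
G_1\times G_2\times\dots\times G_q,
\]
where $G_1$ is the complement of a line arrangement in $\C^2$ and the
other factors are punctured lines. The local system is non-trivial on each
factor. By the K\"unneth formula, the fiber has no non-zero twisted
logarithmic forms of degree less than $q$, and those of degree $q$ have
degree one on each factor.

Write $\om=\sum dx_I\wedge\om_I$, where $\om_I$ involves no $dx_i$, and
take $|I|$ least with $\om_I\neq0$. By generic smoothness, a suitable
compactification of $M$ has relative normal crossings over a dense open
subset of $X^*$. The filtration of logarithmic forms by degree along the
base then shows that $\om_I$ restricts to a non-zero logarithmic form on
the general fiber. Hence $I=\emptyset$. Evaluating $\om$ on tangent
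vectors at general points of $G_2,\dots,G_q$, we obtain a non-zero twisted
logarithmic $1$-form $\xi$ on $G_1$.

Let $\alpha\in\supp\la$ lie in $Y_1\setminus X$, and let $L\subset\C^2$ be
the corresponding line. Let $p\in L$ be an intersection point of the line
arrangement, and let $W$ be the span of the elements of $\A\cap Y_1$ which
vanish at $(x,p)$. Since $x$ is general, $W\cap X=0$, and so
$Y_1=X\oplus W$. An element of the support in $Y_2\setminus X$ is not
proportional modulo $W$ to any other element of the support. Therefore
$\la^W\neq0$. Also $\la_W\ne0$, since $\alpha\in W$. As $\om$ is
primitive, it follows that $\spe_W\om=0$. Consequently $\xi$ has positive
order along the exceptional curve of the blow-up of $p$. It also has
positive order along $L$, this order being non-integral.

Compactify $G_1$ by blowing up in $\PP^2$ all intersection points,
including those on the line at infinity. The zero divisor of the affine
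function $\alpha$ is the sum of the proper transform of $L$ and the
exceptional curves over the points $p\in L\cap\C^2$. Hence
$\alpha^{-1/N}\xi$ is logarithmic. It is therefore closed, and
$d\alpha\wedge\xi=0$. The support contains two such forms $\alpha$ which
are independent modulo $X$. So $\xi=0$, a contradiction.
\end{proof}

\subsection{The induction}
It remains to handle forms which have a splitting.

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
We use induction on $q$. If $q=0$, then $\la=0$. By
Lemma~\ref{lem:residue}(2) and the induction hypothesis, we may assume
that $S(\la)=U$. By Propositions~\ref{prop:one} and \ref{prop:primitive},
we may assume that some $\om\in\Om^q(U,\la)$ has a splitting. Choose a
splitting $(X,i)$ of $\om$ with $i$ as large as possible. Subject to this,
take $r(\la_X)$ as large as possible, and then $\dim X$ as small as
possible. We show that
\[
\dim U/X\le4(q-i)\qquad\text{and}\qquad\dim X\le4i.
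\]

Write $S(\la^X)=R/X$. If $\alpha\notin R$ and $Y=X+\C\alpha$, then $R/X$
injects into $U/Y$, so $\la^Y\neq0$. If a right factor of
$\spe_X^{i,q-i}\om$ had a pole along such an $\alpha$, then $(Y,i+1)$
would be a splitting by \eqref{eq:up}. So by Lemma~\ref{lem:residue}(1),
every right factor $\theta'$ is pulled back from $R/X$.

Suppose that $R\neq U$. Choose $\alpha\in\supp\la$ outside $R$, and put
$Y=X+\C\alpha$. Then $\spe_{Y/X}\theta'=1\otimes\theta'$. By
\eqref{eq:up}, $(Y,i)$ is a splitting, and $r(\la_Y)>r(\la_X)$. This is
excluded by our choice. Thus $R=U$, and
$\dim U/X=r(\la^X)\le4(q-i)$ by induction.

Now apply Lemma~\ref{lem:residue}(2) to a left factor
$\theta\in\Om^i(X,\la_X)$. We obtain $m\ge0$ and a subspace $X'$ with
$S(\la_X)\subset X'\subset X$ and $\theta_{X'}\neq0$. By induction,
\[
\dim X'=r(\la_X)+m\le4(i-m)+m\le4i.
\]
The weight $\la^{X'}$ is non-zero, since it induces $\la^X$. So $(X',i)$
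is a splitting by \eqref{eq:down}, and $r(\la_{X'})=r(\la_X)$. Hence
$X'=X$, and $\dim X\le4i$.
\end{proof}

\section{Some Consequences}
\label{sec:apps}

\subsection{Hodge types}
Two examples complete the proofs of the theorems in the Introduction.

\begin{exm}
\label{exm:sharp}
The reflection arrangement of type $D_4$ is defined by $Q_1Q_2Q_3$, where
\begin{gather*}
Q_1=(x_0^2-x_1^2)(x_2^2-x_3^2),\qquad Q_2=(x_0^2-x_2^2)(x_3^2-x_1^2),\\
Q_3=(x_0^2-x_3^2)(x_1^2-x_2^2).
\end{gather*}
These are members of a well-known pencil, see \cite{PY}: we have
$Q_1+Q_2+Q_3=0$. So $u=-Q_1/Q_3$ maps the complement onto
$\C\setminus\{0,1\}$. The form $(u(1-u))^{-2/3}\,du$ is holomorphic on the
elliptic curve $w^3=u(1-u)$. Its pull-back is a non-zero logarithmic
$1$-form for the weights $\la_j=1/3$. The product of $q$ copies of this
arrangement has rank $4q$, and carries a non-zero logarithmic $q$-form
with all weights equal to $1/3$. This finishes the proof of
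Theorem~\ref{thm:main}.
\end{exm}

\begin{exm}
\label{exm:book}
For $k\ge2$, let $\A$ be the arrangement of rank $k+1$ defined by
$\prod_{j=1}^kx_j(x_j+x_0)$, with all weights equal to $1/2$. The local
system is trivial on the divisor $D=M\cap\{x_0=0\}$. We have
$M\setminus D\simeq\C^*\times(\C\setminus\{0,-1\})^k$, and $\LL$ is
non-trivial on each of the last $k$ factors. So
$H^1(M\setminus D;\LL)=0$, and the Gysin map
$H^0(D;\C)(-1)\to H^2(M;\LL)$ is injective. Thus the type $(1,1)$ occurs
in degree two in arbitrarily large rank.
\end{exm}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
If $r(\la)>4q$, Theorem~\ref{thm:main} excludes $a=q$. Complex conjugation
interchanges $\la$ with $-\la$ and $a$ with $b$, so $b=q$ is excluded as
well. Since $a+b\ge q$, both $a$ and $b$ are positive.

Three lines through the origin of $\C^2$, with all weights $1/3$ or all
weights $2/3$, give classes of degree one and of types $(1,0)$ and
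$(0,1)$. The trivial local system on $\C^*$ gives a class of degree one
and type $(1,1)$. Take the product of Example~\ref{exm:book} with $q-1-b$,
$q-1-a$ and $a+b-q$ copies of these, respectively. The K\"unneth formula
yields a class of degree $q$ and type $(a,b)$.
\end{proof}

\subsection{Milnor fibers and abelian covers}
Let $F=\{\alpha_1\cdots\alpha_n=1\}$ be the Milnor fiber of $\A$. It is a
cyclic cover of $\PP(M)$, and the eigenspaces of its monodromy correspond
to the weights $\la=(k/n,\dots,k/n)$, see \cite{CS}.

\begin{cor}
\label{cor:milnor}
Let $q\ge1$, and let $\A$ have rank greater than $4q$. Then the monodromy
acts trivially on $F^qH^q(F;\C)$, and the eigenspaces of $H^q(F;\C)$ for
eigenvalues other than $1$ have only Hodge types with $1\le a,b\le q-1$. A
smooth projective model of $F$ has no non-zero holomorphic $q$-form. Each
of these statements fails for some arrangement of rank $4q$.
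\end{cor}
\begin{proof}
For $0<k<n$, the number $r(\la)$ is the rank of $\A$, and the cohomology
of $\PP(M)$ injects into that of $M$. So Theorem~\ref{thm:types} applies.
A holomorphic form on a projective model is logarithmic on $F$, hence
invariant. It descends to a holomorphic form on $\PP^{\ell-1}$, and so
vanishes. The last assertion follows from Example~\ref{exm:sharp}, where
the form is pulled back from a product of elliptic curves.
\end{proof}

For instance, in rank at least nine the part of $H^2(F;\C)$ with
eigenvalues other than $1$ is pure of type $(1,1)$. By
Example~\ref{exm:book}, it need not vanish. For general covers, the bound
says that holomorphic forms are of local origin.

\begin{cor}
\label{cor:covers}
On a smooth projective model of a finite abelian cover of $\PP(M)$, every
holomorphic $q$-form is a sum of twisted forms, each pulled back from the
localization of $\A$ at an edge of codimension at most $4q$.
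\end{cor}
\begin{proof}
Decompose the form under the group of the cover. A non-zero component lies
in some $\Om^q(U,\la)$, and has no pole along a hyperplane of weight zero.
Apply Lemma~\ref{lem:residue}(1) and Theorem~\ref{thm:bound}.
\end{proof}

\subsection{Cohomology support loci}
In degree one, no Hodge type is left in Theorem~\ref{thm:types}, and the
weights need not be rational.

\begin{cor}
\label{cor:H1}
If $\la\in\C^n$ and $H^1(M;\LL)\neq0$, then $r(\la)\le4$. If $\A$ has rank
at least five, then the monodromy on $H^1(F;\C)$ is trivial and
$b_1(F)=n-1$.
\end{cor}
\begin{proof}
The locus of rank one local systems with $H^1\neq0$ is a finite union of
torsion translates of subtori \cite{Ar,BW}. So torsion points are Zariski
dense in a component through $\LL$. Non-trivial monodromy about a given
hyperplane is an open condition. Hence some rational local system with
$H^1\ne0$ has support containing that of $\LL$, and
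Theorem~\ref{thm:types} applies to it. The second statement follows from
Corollary~\ref{cor:milnor}, since $b_1(\PP(M))=n-1$.
\end{proof}

By the lower bound for local system Betti numbers in \cite[\S3]{CO},
applied to a small multiple of $\la$, the hyperplanes with $\la_j\neq0$
have rank at most four whenever $\la$ lies in the first resonance variety.
This replaces the bound five of \cite{PY} by the optimal one.

\begin{rem}
The results above restrict $H^q(M;\LL)$, but do not compute it. For
$q\ge2$, Example~\ref{exm:book} shows that no hypothesis on $r(\la)$ alone
forces the whole group to vanish. The classes constructed here in large
rank are Gysin images from linear subspaces on which the weights cancel.
We do not know whether every class is a sum of Gysin images from proper
linear subspaces as soon as $r(\la)>4q$.
\end{rem}

\begin{thebibliography}{CDO}

\bibitem[Ar]{Ar} D.~Arapura, {\em Geometry of cohomology support loci for
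local systems I}, J. Algebraic Geom. {\bf 6} (1997), 563--597.

\bibitem[Bo]{Bo} F.~Bogomolov, {\em Holomorphic tensors and vector bundles
on projective varieties}, Math. USSR-Izv. {\bf 13} (1979), 499--555.

\bibitem[BP]{BP} M.~de Borbon, D.~Panov, {\em A Miyaoka-Yau inequality for
hyperplane arrangements}, preprint, 2024.

\bibitem[BW]{BW} N.~Budur, B.~Wang, {\em Cohomology jump loci of
quasi-projective varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 48}
(2015), 227--236.

\bibitem[CDO]{CDO} D.~Cohen, A.~Dimca, P.~Orlik, {\em Nonresonance
conditions for arrangements}, Ann. Inst. Fourier {\bf 53} (2003),
1883--1896.

\bibitem[CO]{CO} D.~Cohen, P.~Orlik, {\em Arrangements and local systems},
Math. Res. Lett. {\bf 7} (2000), 299--316; arXiv:math/9907117.

\bibitem[CS]{CS} D.~Cohen, A.~Suciu, {\em On Milnor fibrations of
arrangements}, J. London Math. Soc. {\bf 51} (1995), 105--119.

\bibitem[DP]{DP} C.~De Concini, C.~Procesi, {\em Wonderful models of
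subspace arrangements}, Selecta Math. {\bf 1} (1995), 459--494.

\bibitem[De]{De} P.~Deligne, {\em Th\'eorie de Hodge II}, Publ. Math. IHES
{\bf 40} (1971), 5--57.

\bibitem[Di]{Di} A.~Dimca, {\em On the Milnor monodromy of the irreducible
complex reflection arrangements}, arXiv:1606.04048.

\bibitem[DSW]{DSW} Z.~Dvir, S.~Saraf, A.~Wigderson, {\em Improved rank
bounds for design matrices and a new proof of Kelly's theorem}, Forum
Math. Sigma {\bf 2} (2014), e4.

\bibitem[EPS]{EPS} N.~Elkies, L.~Pretorius, K.~Swanepoel,
{\em Sylvester-Gallai theorems for complex numbers and quaternions},
Discrete Comput. Geom. {\bf 35} (2006), 361--373.

\bibitem[EV]{EV} H.~Esnault, E.~Viehweg, {\em Lectures on Vanishing
Theorems}, DMV Seminar, vol.~20, Birkh\"auser, 1992.

\bibitem[GK]{GK} J.~Geelen, M.~Kroeker, {\em A Sylvester-Gallai-type
theorem for complex-representable matroids}, arXiv:2212.03307.

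\bibitem[Ha]{Ha} S.~Hansen, {\em A generalization of a theorem of
Sylvester on the lines determined by a finite point set}, Math. Scand.
{\bf 16} (1965), 175--180.

\bibitem[Ke]{Ke} L.~M.~Kelly, {\em A resolution of the Sylvester-Gallai
problem of J.-P.~Serre}, Discrete Comput. Geom. {\bf 1} (1986), 101--104.

\bibitem[KN]{KN} G.~Kempf, L.~Ness, {\em The length of vectors in
representation spaces}, Lecture Notes in Math., vol.~732, Springer, 1979,
233--243.

\bibitem[KL]{KL} M.~Kroeker, B.~Lund, {\em Ordinary lines, point degrees,
and matroid density}, arXiv:2610.21415.

\bibitem[MP]{MP} A.~M\u{a}cinic, \c{S}.~Papadima, {\em On the monodromy
action on Milnor fibers of graphic arrangements}, Topology Appl.
{\bf 156} (2009), 761--774.

\bibitem[MFK]{MFK} D.~Mumford, J.~Fogarty, F.~Kirwan, {\em Geometric
Invariant Theory}, 3rd ed., Springer, 1994.

\bibitem[Ox]{Ox} J.~Oxley, {\em Matroid Theory}, 2nd ed., Oxford
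University Press, 2011.

\bibitem[PY]{PY} J.~V.~Pereira, S.~Yuzvinsky, {\em Completely reducible
hypersurfaces in a pencil}, Adv. Math. {\bf 219} (2008), 672--688.

\bibitem[XYZ]{XYZ} B.~Xie, C.~Yu, Z.~Zheng, {\em Monodromy eigenvalues of
Milnor fibers for line arrangements}, arXiv:2609.06416.

\end{thebibliography}

\end{document}
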